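\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\betaeff}{\beta_{\operatorname{eff}}}
\newcommand{\err}{\mathsf{o}}

\title{Spin correlations of the two dimensional Villain model\\ throughout the BKT phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large-distance behaviour of all multi-point spin correlations of the two dimensional Villain model at every temperature of the Berezinskii--Kosterlitz--Thouless phase, including the transition point. Up to one slowly varying factor for each spin, the correlations are those of a Gaussian spin wave. The effective inverse temperature is the helicity modulus, whatever the charges. Combined with the low temperature theorem of Park and Wu, this proves their multi-point conjecture. The argument rests on correlation inequalities and uses no renormalisation group.
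\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

The Villain model \cite{Vil} at inverse temperature $\beta>0$ on a finite graph $G$, possibly with multiple edges, is the probability measure on angles $\theta_x\in\R/2\pi\Z$ with density proportional to
\[
 \prod_{\{x,y\}\in E(G)} v_\beta(\theta_x-\theta_y),\qquad
 v_\beta(\theta)=\sum_{m\in2\pi\Z}e^{-\frac\beta2(\theta-m)^2}.
\]
We write $\E_G$ for its expectation. By the Ginibre inequality \cite{Gin}, the measures on large boxes of $\Z^2$ converge to a translation invariant limit $\E_{\beta,\Z^2}$.

Berezinskii \cite{Ber} and Kosterlitz and Thouless \cite{KT,Kos} predicted that for all $\beta$ above a critical value $\beta_c$, the spins behave at large distances like $e^{i\Phi}$, where $\Phi$ is a Gaussian free field at an effective inverse temperature. McBryan and Spencer \cite{MS} proved a power law upper bound on the two-point function, and Fr\"ohlich and Spencer \cite{FS} proved a power law lower bound for large $\beta$. It is also known that the decay is exponential for $\beta<\beta_c$ and polynomial for $\beta\ge\beta_c$, see \cite{AHPS,vEL,Lam}. The range $\beta\ge\beta_c$ is the BKT phase.

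Park and Wu \cite[Theorem~1.1]{PW} recently obtained sharp asymptotics at low temperature. They show that for each integer $n\ne0$ there is $\beta_0(n)$ such that, for $\beta\ge\beta_0(n)$,
\begin{equation}\label{eq:PW}
 \E_{\beta,\Z^2}\big[e^{in(\theta_x-\theta_y)}\big]
 =C(\beta,n)\,|x-y|^{-\frac{n^2}{2\pi\betaeff(n)}}\Big(1+O\Big(\frac1{\log|x-y|}\Big)\Big),
\end{equation}
with $C(\beta,n)>0$ and with a constant $\betaeff(n)$ which is allowed to depend on the charge. They conjecture a corresponding product formula for multi-point functions.

In this paper we treat the whole BKT phase, any number of points and arbitrary charges, and we identify the exponent. Let $Z_\ell(p)$ be the partition function on $\{0,\dots,\ell\}^2$ with the boundary angles fixed to $\theta_x=px_1$, where only edges with an interior endpoint are kept. The \emph{helicity modulus} is
\begin{equation}\label{eq:helicity}
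 \betaeff=-\lim_{\ell\to\infty}\ell^{-2}(\log Z_\ell)''(0).
\end{equation}
A positive function $A$ is \emph{slowly varying} if $A(\lambda N)/A(N)\to1$ as $N\to\infty$, for every $\lambda>0$.

\begin{theorem}\label{thm:main}
For every $\beta>0$ the limit \eqref{eq:helicity} exists and lies in $[0,\beta]$.
\begin{enumerate}
\item[(i)] If $\betaeff=0$, then $\E_{\beta,\Z^2}[e^{i(\theta_x-\theta_y)}]$ decays faster than any power of $|x-y|$.
\item[(ii)] If $\betaeff>0$, there are slowly varying functions $A_n=A_{-n}$, $n\in\Z\setminus\{0\}$, with the following property. Let $n_1,\dots,n_q$ be non-zero integers with sum zero, let $z_1,\dots,z_q\in\R^2$ be distinct, and let $x_j=x_j(N)\in\Z^2$ satisfy $x_j/N\to z_j$. Then, as $N\to\infty$,
\begin{equation}\label{eq:main}
 \E_{\beta,\Z^2}\Big[\prod_{j}e^{in_j\theta_{x_j}}\Big]
 =(1+o(1))\prod_jA_{n_j}(N)\prod_{i<j}|x_i-x_j|^{\frac{n_in_j}{2\pi\betaeff}} .
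\end{equation}
In particular, as $|x-y|\to\infty$ in any direction,
\begin{equation}\label{eq:two}
 \E_{\beta,\Z^2}\big[e^{in(\theta_x-\theta_y)}\big]=(1+o(1))\,A_n(|x-y|)^2\,|x-y|^{-\frac{n^2}{2\pi\betaeff}} .
\end{equation}
\end{enumerate}
\end{theorem}

Thus $\betaeff>0$ exactly when $\beta\ge\beta_c$. Correlations of non-zero total charge vanish by rotation invariance, so \eqref{eq:main} gives the scaling limit of every spin correlation in the BKT phase. The normalisation is explicit: $A_n(N)N^{-n^2/4\pi\betaeff}$ is the expectation of $e^{in\theta_0}$ in the disc of radius $N$ with boundary angles zero.

The proof of Theorem~\ref{thm:main} uses neither \cite{PW} nor the preprints discussed in Section~\ref{sec:related}. Combining it with them gives two corollaries.

\begin{corollary}\label{cor:low}
If $\beta\ge\beta_0(n)$, then $\betaeff(n)=\betaeff$ in \eqref{eq:PW}. In the setting of Theorem~\ref{thm:main}(ii), if $\beta\ge\max_j\beta_0(n_j)$, then
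\[
 \E_{\beta,\Z^2}\Big[\prod_{j}e^{in_j\theta_{x_j}}\Big]
 =(1+o(1))\prod_jC(\beta,n_j)^{1/2}\prod_{i<j}|x_i-x_j|^{\frac{n_in_j}{2\pi\betaeff}} .
\]
\end{corollary}

This is the conjecture of \cite[Section~1]{PW}, with the sign of the exponent chosen to agree with \eqref{eq:PW}.

\begin{corollary}\label{cor:crit}
At $\beta=\beta_c$, formula \eqref{eq:main} holds with exponents $n_in_j/4$. In particular, the critical two-point function of the Villain model is $|x-y|^{-1/4}$ times a slowly varying function of $|x-y|$, up to a factor $1+o(1)$.
\end{corollary}

A slowly varying factor cannot be avoided in a statement which covers the whole phase, since $A_1(N)$ is predicted to grow like $(\log N)^{1/16}$ at $\beta_c$ \cite{Kos}. We do not prove this prediction. Nor do we prove that $A_n$ converges for every $\beta>\beta_c$: we know this only in the range of Corollary~\ref{cor:low}, where it comes from \eqref{eq:PW}. Our method gives no rate in \eqref{eq:main}, and we do not treat the XY model.

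\subsection{Related works}\label{sec:related}

The Villain model is dual to the Discrete Gaussian (DG) height model \cite{JKKN,FS}. Bauerschmidt, Park and Rodriguez \cite{BPR1,BPR2} proved by a renormalisation group analysis that the DG model at high temperature converges to the Gaussian free field, and \cite{PW} extends that analysis to the line observable dual to a pair of spins. Garban and Sep\'ulveda \cite{GS} gave quantitative bounds on the contribution of vortices to the exponent.

The closest results outside the perturbative regime are in recent preprints of OpenAI. In \cite{OAI1}, the DG model is shown to converge to the Gaussian free field throughout its rough phase, and the effective temperature at the threshold is computed. The same paper proves convergence of the Villain and XY spin fields in a box with fixed boundary angles, but only at sufficiently low temperature. It notes that the extension of the spin results up to the transition requires further arguments. Theorem~\ref{thm:main} provides this extension for the infinite volume Villain correlations. For the XY model, \cite{OAI2} identifies the exponent of the two-point function along an axis in terms of the dual height coefficient and shows that it equals $1/4$ at criticality. The preprints \cite{OAI3,OAI4} obtain, at the critical point of that model, the scaling limit of the spin field in a box and the logarithmic correction along an axis.

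\subsection{Overview of the method}

Section~\ref{sec:gauss} writes spin correlations as Gaussian sums over shifted lattices. The main tool is an inequality of Regev and Stephens-Davidowitz \cite{RSD}, which was first applied to this model in \cite{AHPS}. It says that minus the logarithm of a correlation satisfies one half of the parallelogram law. A sharp lower bound for all charge configurations and a sharp upper bound for a few of them therefore give a sharp upper bound for all.

Part I concerns a single scale. Section~\ref{sec:eff} shows that the dual heights are asymptotically Gaussian with variance $\betaeff$. Section~\ref{sec:single} computes the energy of a charge placed on a macroscopic disc. For the upper bound we cut the annulus around the disc and pin the heights on the two sides of the cut. Weak pinning can be analysed with the Gaussian limit. A cluster argument shows that exact pinning costs no more than weak pinning with slightly displaced centres.

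Part II passes from discs to points. In Section~\ref{sec:dec}, the negative correlation between the two components of a spin shows that a distant wired boundary, or a small wired disc, can be removed at a small relative cost. In Section~\ref{sec:prop}, we place an auxiliary wired disc near the charge, use it to carry the charge to a much larger scale, and then remove it. The deviation from Gaussian behaviour over an arbitrarily long range of scales is then at most four times the deviation over a short initial range, up to a small error. This forces the deviation to vanish. Section~\ref{sec:multi} concludes.

\subsection{Relation to the earlier arguments}

The definition of the effective temperature through free squares, and the strategy of cutting a domain and showing that the resulting bound is saturated, are those of \cite{OAI1}. The Gaussian limit of Section~\ref{sec:eff} is essentially contained there. We include a short proof, which obtains saturation from a spectral representation, a tool used for the six-vertex model in \cite{DKLM}. Proposition~\ref{prop:lower} is the McBryan--Spencer argument with a renormalised stiffness, as in \cite{OAI2}. A formula like Proposition~\ref{prop:annulus} and the normalisation by the central magnetisation appear for the critical XY model in \cite{OAI3}, with different proofs. Lemma~\ref{lem:pin} uses the sign clusters of Lupu \cite{Lup}. The new steps are Lemmas~\ref{lem:pin}, \ref{lem:remove} and \ref{lem:prop}.

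\subsection{Basic Notations}

We fix $\beta$ and write $a=\betaeff$. When $a>0$ we set
\[
 \kappa=\frac1{4\pi a}.
\]
Constants $c,C$ may depend on $\beta$ and on the charges. We let $B_r(x)=\{y\in\Z^2:|y-x|<r\}$ and $B_r=B_r(0)$, so that $B_1=\{0\}$. To \emph{wire} a set of vertices means to identify them and delete the resulting loops. A 1-form is an antisymmetric function on oriented edges, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to the sum over unoriented edges. For a complex centred variable, $\Var X=\E|X|^2$.

\section{Lattice Gaussian form of the spin observables}\label{sec:gauss}

\subsection{Gaussian sums on lattices}

Let $\cL$ be a discrete subgroup of a Euclidean space. Let $Q$ be a non-negative quadratic form which is positive definite on the span of $\cL$. Define
\[
 \Theta(x,A)=\sum_{w\in\cL+x}e^{-\frac12Q(w)+i(w,A)},\qquad
 \psi(x)=-\log\frac{\Theta(x,0)}{\Theta(0,0)},\qquad
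 \chi(A)=\frac{\Theta(0,A)}{\Theta(0,0)} .
\]
Let $\Lambda(t)=\log\E e^{(w,t)}$, where $w\in\cL$ has weight $e^{-Q(w)/2}$. The next lemma is essentially from \cite{RSD}, and item (iii) is a form of the inequality of \cite{MMP}.

\begin{lemma}\label{lem:RSD}
\begin{enumerate}
\item[(i)] $\chi>0$, and $\frac12\min_{u\in\operatorname{span}\cL}Q(x+u)\le\psi(x)\le\frac12Q(x)$.
\item[(ii)] For all $x,y$,
\begin{equation}\label{eq:par}
 \psi(x+y)+\psi(x-y)\le2\psi(x)+2\psi(y).
\end{equation}
Consequently, for every integer $j\ge1$,
\begin{equation}\label{eq:tri}
 \psi(jx)\le j^2\psi(x),\qquad \psi(x+y)\le(1+j^{-1})\psi(x)+(1+j)\psi(y).
\end{equation}
\item[(iii)] $|\Theta(x,A)|\le e^{-\psi(x)}\Theta(0,A)$.
\item[(iv)] Increasing $Q$ increases $\psi$. Replacing $\cL$ by a subgroup increases $\psi$ and $\chi$.
\item[(v)] If $Q=\|\cdot\|^2/\beta$, then $\frac12\Var(w,t)\le\Lambda(t)\le\frac\beta2\|t\|^2$. Replacing $\cL$ by a subgroup decreases $\Lambda(t)$ and $\Var(w,t)$.
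\end{enumerate}
\end{lemma}

\begin{proof}
Poisson summation gives $\chi>0$, and $\psi\ge0$ on the span of $\cL$. Splitting off the part of $x$ which is $Q$-orthogonal to the span gives the lower bound in (i). The upper bound follows by pairing $w$ with $-w$.

For $c\in\cL/2\cL$ let $\vartheta_c(x,A)=\sum_{u\in2\cL+c+x}e^{-Q(u)/4+i(u,A)/2}$. The change of variables $(w,w')\mapsto(w+w',w-w')$ gives
\[
 \Theta(x,A)\Theta(y,B)=\sum_c\vartheta_c(x+y,A+B)\,\vartheta_c(x-y,A-B).
\]
In particular $\Theta(x,A)\Theta(0,0)=\sum_c\vartheta_c(x,A)^2$ and $\Theta(x,0)\Theta(0,A)=\sum_c|\vartheta_c(x,A)|^2$, which proves (iii). Taking $A=B=0$ and using the Cauchy--Schwarz inequality proves \eqref{eq:par}. It follows that $j\mapsto\psi(x+jy)-j^2\psi(y)$ is concave on $\Z$. Together with $\psi\ge0$, this gives \eqref{eq:tri}.

Adding $(w,A)^2$ to $Q$ amounts to averaging $\Theta(\cdot,gA)$ over a standard Gaussian $g$, so it increases $\psi$ by (iii). Let $\mathcal M\subset\cL$ be a subgroup. By \eqref{eq:par} and the inequality of arithmetic and geometric means,
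\[
 \tfrac12\big(\Theta_{\mathcal M}(c+x,0)+\Theta_{\mathcal M}(c-x,0)\big)\ge e^{-\psi_{\mathcal M}(x)}\Theta_{\mathcal M}(c,0).
\]
Summing over $c\in\cL/\mathcal M$ gives $\psi_\cL\le\psi_{\mathcal M}$. Summing (iii) for $\mathcal M$ over the same cosets gives $\chi_\cL\le\chi_{\mathcal M}$.

In (v) we have $\Lambda(t)=\frac\beta2\|t\|^2-\psi(\beta t)$. Hence $\Lambda(t)\ge j^2\Lambda(t/j)\to\frac12\Var(w,t)$, and the other claims follow from (i) and (iv).
\end{proof}

\subsection{Flows}

The Fourier coefficients of $v_\beta$ are proportional to $e^{-k^2/2\beta}$. For an integer-valued charge $\rho$ with sum zero on a finite graph $G$, we therefore have
\begin{equation}\label{eq:flows}
 F_G(\rho):=\E_G\big[e^{i(\rho,\theta)}\big]=\frac{Z_G(\rho)}{Z_G(0)},\qquad
 Z_G(\rho)=\sum_{w:\,\operatorname{div}w=\rho}e^{-\|w\|^2/2\beta},
\end{equation}
where $w$ runs over integer 1-forms, which we call flows. So $\psi_G(\rho):=-\log F_G(\rho)$ is the function $\psi$ of the lattice of divergence-free flows, evaluated at any flow with divergence $\rho$. It satisfies \eqref{eq:par} and \eqref{eq:tri}. We also use the following three facts.
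\begin{itemize}
\item \emph{Monotonicity.} Adding edges or wiring vertices increases $F_G(\rho)$, by Lemma~\ref{lem:RSD}(iv).
\item \emph{Factorisation.} If $G$ consists of several graphs joined at one vertex, then $F_G$ is the product of their correlations, with the common vertex absorbing the charge of each.
\item \emph{Boundary conditions.} For a vertex set $\Sigma$, Lemma~\ref{lem:RSD}(iii) applied to the flows which are divergence-free outside $\Sigma$ gives
\begin{equation}\label{eq:MMP}
 \big|\E_G[e^{i(\rho,\theta)}\mid\theta_\Sigma]\big|\le\E_G[e^{i(\rho,\theta)}\mid\theta_\Sigma\equiv0]=F_{G/\Sigma}(\rho),
\end{equation}
where $G/\Sigma$ is $G$ with $\Sigma$ wired.
\end{itemize}

For $1\le r\le R$, let $G(r,R)$ be $\Z^2$ with $B_r$ wired to a vertex $o$ and $\Z^2\setminus B_R$ wired to a vertex $\partial$. The central quantity of this paper is
\[
 m_n(r,R)=\psi_{G(r,R)}(n\delta_o-n\delta_\partial).
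\]
It is even in $n$, decreasing in $r$ and increasing in $R$. The effective resistance of $G(r,R)$ is at least $c\log(R/r)$ when $R\ge4r$, so Lemma~\ref{lem:RSD}(i) gives
\begin{equation}\label{eq:bare}
 m_n(r,R)\ge c\,n^2\log(R/r),\qquad R\ge4r,
\end{equation}
with $c$ depending only on $\beta$.

\subsection{Heights}

Let $D$ be a finite connected subgraph of the dual lattice. The DG model on $D$ with free boundary gives weight $e^{-\|\nabla h\|^2/2\beta}$ to $h\in\Z^D$, taken modulo constants. For a 1-form $t$ we write $\Lambda_D(t)=\log\E e^{(\nabla h,t)}$ and $\Var_D(t)=\Var(\nabla h,t)$.

If $D$ is a square, rotating the edges by $\pi/2$ turns the gradients on $D$ into the flows on the crossing edges which are divergence-free at the enclosed vertices. In particular $Z_\ell(p)/Z_\ell(0)$ is the characteristic function of $(\nabla h,\mathbf e_1)$ on an $\ell\times\ell$ square, where $\mathbf e_1$ is the constant unit 1-form. Thus \eqref{eq:helicity} is the limit of $|D|^{-1}\Var_D(\mathbf e_1)$ along squares.

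Let $D_1,D_2,\dots$ be disjoint connected subgraphs of $D$, and let $E_0$ be the set of remaining edges. The gradients on $D$ form a subgroup of the direct sum of the gradients on the $D_i$ and $\Z^{E_0}$. Lemma~\ref{lem:RSD}(v) gives the \emph{cutting inequality}
\begin{equation}\label{eq:cut}
 \Lambda_D(t)\le\sum_i\Lambda_{D_i}(t)+\frac\beta2\sum_{e\in E_0}t_e^2,
\end{equation}
and the same inequality for $\frac12\Var$.

\section*{Part I. Analysis at a Single Scale}
\addcontentsline{toc}{section}{Part I. Analysis at a Single Scale}

\section{Effective temperature}\label{sec:eff}

\subsection{Thermodynamic limit}

\begin{lemma}\label{lem:thermo}
For every periodic complex 1-form $t$, the limit $\|t\|_*^2=\lim|D|^{-1}\Var_D(t)$ exists. It is taken along rectangles with sides parallel to the axes or to the diagonals, as both side lengths tend to infinity. It is a Hermitian form, is invariant under lattice symmetries, and vanishes on curls of periodic functions. For constant $p$ we have $\|p\|_*^2=a|p|^2$, with $a\in[0,\beta]$.
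\end{lemma}

\begin{proof}
Pack a large rectangle with translates of a fixed rectangle $D$ by periods of $t$, and apply \eqref{eq:cut}. The proportion of remaining edges is small when $D$ is large, so the upper limit is at most the lower limit. A curl agrees, except on edges near the boundary, with the curl of a function supported inside the rectangle, and the latter is orthogonal to $\nabla h$. The other claims follow from symmetry and Lemma~\ref{lem:RSD}(v).
\end{proof}

Let $t$ be a continuous vector field, and let $t_N$ be 1-forms such that $Nt_N$ converges uniformly to $t$ after space is rescaled by $1/N$. Let $U$ be a bounded open set whose boundary has measure zero. Pack $NU$ with the $\ell\times\ell$ squares $S$ of a grid, and let $E_0$ be the remaining edges meeting $NU$. For fixed $\ell$ we have $\Lambda_S(t_N)=\frac12\Var_S(t_N)+O(N^{-4})$. Hence
\begin{equation}\label{eq:block}
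 \limsup_{\ell\to\infty}\limsup_{N\to\infty}\Big(\sum_S\Lambda_S(t_N)+\frac\beta2\sum_{e\in E_0}t_N(e)^2\Big)\le\frac a2\int_U|t|^2 .
\end{equation}

\subsection{Long wavelengths}

For rational $k/2\pi\notin\Z^2$, let $e_k(x)=e^{ik\cdot x}$ and $s_i=2-2\cos k_i$, and set
\[
 \alpha(k)=\frac{\|\nabla e_k\|_*^2}{s_1+s_2}\in[0,\beta].
\]

\begin{lemma}\label{lem:alpha}
$\alpha(k)\to a$ as $k\to0$.
\end{lemma}

\begin{proof}
On an $\ell\times\ell$ square, $\nabla e_k/\sqrt{s_1+s_2}$ is within $O(\ell|k|)$ of a constant unit vector. So \eqref{eq:cut} gives $\limsup\alpha(k)\le a$. We may now assume $a>0$.

Identify the dual lattice with $\Z^2$, and consider two strips with free boundary. In the strip $|x_2|\le W$, let $Y_j=\sum_{x_2}e^{ik_2x_2}(h(j+1,x_2)-h(j,x_2))$. In the strip $|x_1-x_2|\le W$, let $Y_j$ be the sum of $\nabla h$ over all edges between the lines $x_1+x_2=2j$ and $x_1+x_2=2j+2$, oriented towards the second line.

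In both cases the transfer operator acting on the heights of a slice, modulo constants, is self-adjoint and Hilbert--Schmidt with a positive kernel. Its top eigenvalue is therefore simple and isolated. So in the infinite strip $C_j=\E[Y_j\overline{Y_0}]$ decays exponentially, and the variance per unit length of $\sum_je^{ij\omega}Y_j$ in a long free rectangle converges to
\[
 \sigma_W(\omega)=\sum_{j\in\Z}C_je^{ij\omega}.
\]
Both strips are reflection positive across every transverse line of sites, and the reflection maps each $Y_j$ to the negative of some $Y_{j'}$.

\emph{Diagonal strip.} Reflection positivity gives $C_j\le0$ for $j\ne0$, so $\sigma_W(\omega)\ge\sigma_W(0)$. Let $t^\omega$ be the 1-form equal to $e^{ij\omega}$ on the edges of $Y_j$. Letting $W\to\infty$ gives $\|t^\omega\|_*^2\ge\|t^0\|_*^2=2a$. For $k=(\omega/2,\omega/2)$ we have $t^\omega=\nabla e_k/(i\omega/2)+O(\omega)$ uniformly. Hence
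\begin{equation}\label{eq:diag}
 \alpha(k_2,k_2)\ge a-O(|k_2|).
\end{equation}

\emph{Horizontal strip.} The matrix $(-C_{j+j'+1})_{j,j'\ge0}$ is positive semi-definite. So $-C_{j+1}=\int\lambda^j\,\nu(d\lambda)$ for a positive measure $\nu$ with compact support in $(-1,1)$. Summing the geometric series gives
\begin{equation}\label{eq:spectral}
 \frac{\sigma_W(k_1)}{s_1}=\frac{\sigma_W(0)}{s_1}+\int\frac{1+\lambda}{1-\lambda}\,\frac{\nu(d\lambda)}{(1-\lambda)^2+\lambda s_1}.
\end{equation}
The 1-form $e_k\mathbf e_1$ differs by a curl from a multiple of $\nabla e_k$. Projecting it, we find
\[
 \frac{\sigma_W(k_1)}{2W+1}\longrightarrow\|e_k\mathbf e_1\|_*^2=\frac{s_1\,\alpha(k)}{s_1+s_2}.
\]
For $k_2=0$, \eqref{eq:spectral} therefore gives $\alpha(k_1,0)\ge a$.

Now fix $k_2\ne0$. The right side of \eqref{eq:spectral} is a positive combination of reciprocals of positive affine functions of $s_1\in(0,4)$. By the Cauchy--Schwarz inequality, its reciprocal is concave. Thus $(s_1+s_2)/\alpha(k)$ is concave in $s_1$. Given $\epsilon>0$, for small $k$ this function is at least $(1-\epsilon)(s_1+s_2)/a$. At $s_1=s_2$ it is at most $2(1+\epsilon)s_2/a$, by \eqref{eq:diag}. For $s_1>s_2$, apply concavity at the points $0^+<s_2<s_1$, with $\tau=s_2/s_1$. After division by $s_2$ this gives
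\[
 \frac{2(1+\epsilon)}a\ge\frac{(1-\tau)(1-\epsilon)}a+\frac{1+\tau}{\alpha(k)} .
\]
So $\alpha(k)\ge a/(1+3\epsilon)$. The case $s_1<s_2$ follows by symmetry.
\end{proof}

\subsection{Gaussian limit}

Let $\Omega$ be a simply connected Lipschitz polygon which is the union of a family $\mathcal S$ of squares of a grid of rational mesh. Let $N\to\infty$ through integers for which the rescaled squares $NS$ have corners in $\Z^2$. Let $D_N$ be the part of the dual lattice in $N\Omega$, and let $\bar h_S$ be the average of $h$ over $NS$.

\begin{proposition}\label{prop:GFF}
Let $a>0$. Under the DG measure on $D_N$, the vector $(\bar h_S)_{S\in\mathcal S}$, viewed modulo the addition of a common integer, converges in law to $(\bar\phi_S+\mathcal U)_{S\in\mathcal S}$. Here $\phi$ is the mean-zero Neumann free field on $\Omega$ with formal density $\exp(-\frac1{2a}\int|\nabla\phi|^2)$, $\bar\phi_S$ is its average on $S$, and $\mathcal U$ is independent and uniform on $[0,1]$.
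\end{proposition}

\begin{proof}
Let $\varphi\in C_c^\infty(\R^2)$ and $\varphi_N=\varphi(\cdot/N)$. By \eqref{eq:cut} and \eqref{eq:block},
\[
 \limsup\Lambda_{D_N}(\nabla\varphi_N)\le\frac a2\int_\Omega|\nabla\varphi|^2 .
\]
Choose a square of integer side $T$ whose interior contains $\Omega$ and the support of $\varphi$. Extend $\varphi_N$ periodically with period $TN$. Distinct Fourier modes are orthogonal for the translation invariant form $\|\cdot\|_*$, so Lemma~\ref{lem:alpha} gives $(TN)^2\|\nabla\varphi_N\|_*^2\to a\int_{\R^2}|\nabla\varphi|^2$. Now cut the plane into period cells, and cut each cell into a copy of $D_N$ and small squares. By \eqref{eq:cut} and \eqref{eq:block},
\[
 a\int_{\R^2}|\nabla\varphi|^2\le\liminf\Var_{D_N}(\nabla\varphi_N)+a\int_{\R^2\setminus\Omega}|\nabla\varphi|^2 .
\]
Since $\Lambda\ge\frac12\Var$, we obtain $\Lambda_{D_N}(\nabla\varphi_N)\to\frac a2\int_\Omega|\nabla\varphi|^2$. This holds for all multiples of $\varphi$, so $(\nabla h,\nabla\varphi_N)$ has a Gaussian limit.

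We must find the limit of $\chi_N(u)=\E\exp(i\sum_Su_S\bar h_S)$ whenever $\sum_Su_S\in2\pi\Z$. Suppose first that $\sum_Su_S=0$. Then $\sum_Su_S\bar h_S=(\nabla h,t_N)$, where $Nt_N$ converges in $L^2(\Omega)$ after rescaling. The limit can be approximated in $L^2$ by the sum of some $\nabla\varphi$ and the curl of a smooth function compactly supported in $\Omega$. The discrete curl does not contribute, and the error is controlled by $\Var_D(t)\le\beta\|t\|^2$. So the limit is Gaussian, with variance
\begin{equation}\label{eq:var}
 a\sup_\varphi\frac{(\sum_Su_S\bar\varphi_S)^2}{\int_\Omega|\nabla\varphi|^2},
\end{equation}
as claimed.

Suppose next that $\sum_Su_S$ is a non-zero multiple of $2\pi$. Take a large square containing $\Omega$ and a translate $\Omega'$ at distance $T$. Put the coefficients $u$ on $\Omega$ and $-u$ on $\Omega'$. The corresponding character factorises into a function of the gradients on $N\Omega$ and a function of those on $N\Omega'$. By Lemma~\ref{lem:RSD}(iv), its expectation in the large square is at least $\chi_N(u)^2$. The total coefficient is zero, so the first case applies in the large square, and a logarithmic test function shows that \eqref{eq:var} is at least $c\log T$ there. Since $T$ is arbitrary, $\chi_N(u)\to0$.
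\end{proof}

\section{Energy of macroscopic charges}\label{sec:single}

\subsection{Lower bound}

Let $N\to\infty$. For $j=1,\dots,q$, let $x_j/N\to z_j$ and $r_j/N\to\varrho_j>0$, where the $z_j$ are distinct. Let $R/N\to\varrho$, and let $1\le r_j^0\le r_j$ depend arbitrarily on $N$. We assume one of the following:
\begin{itemize}
\item $q=1$, $z_1=0$ and $\varrho_1<\varrho$, in which case we set $\varepsilon=0$;
\item $q\ge2$ and $\varepsilon:=\max_j\varrho_j/\min_{i\ne j}|z_i-z_j|+\max_j|z_j|/\varrho\le1/10$.
\end{itemize}
Let $G$ be $\Z^2$ with each $B_{r_j^0}(x_j)$ wired to a vertex $o_j$ and $\Z^2\setminus B_R$ wired to $\partial$. Let $\rho=\sum_jn_j(\delta_{o_j}-\delta_\partial)$.

\begin{proposition}\label{prop:lower}
If $a>0$, then
\[
 \liminf_{N\to\infty}\Big(\psi_G(\rho)-\sum_jm_{n_j}(r_j^0,r_j)\Big)
 \ge\kappa\Big(\sum_jn_j^2\log\frac\varrho{\varrho_j}+2\sum_{i<j}n_in_j\log\frac\varrho{|z_i-z_j|}\Big)-C\varepsilon .
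\]
If $a=0$, $q=1$ and $n_1\ne0$, the left side is $+\infty$.
\end{proposition}

\begin{proof}
Let $u$ be smooth, with compact support in $\{|z|<\varrho\}$, and equal to a constant $u_j$ near the closed disc of radius $\varrho_j$ around $z_j$. Let $t=-\nabla(u(\cdot/N))$. Every flow with divergence $\rho$ satisfies $(w,t)=\sum_jn_ju_j$. If $w_0$ is one such flow, completing the square gives
\[
 F_G(\rho)=\exp\Big(-\sum_jn_ju_j+\frac\beta2\|t\|^2-\psi(w_0-\beta t)\Big).
\]
By Lemma~\ref{lem:RSD}(iv), the right side increases when we drop divergence constraints. Pack a neighbourhood of the support of $t$ with $\ell\times\ell$ dual squares. Keep only the constraints at the vertices enclosed by these squares and at the vertices of the discs $B_{r_j}(x_j)$. The sum then factorises. The $j$-th disc, on which $t=0$, contributes $e^{-m_{n_j}(r_j^0,r_j)}$. A square $S$ contributes $e^{\Lambda_S}$ evaluated at the rotation of $t$. Any other edge contributes at most $e^{\beta t_e^2/2}$. By \eqref{eq:block}, the lower limit in the statement is at least
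\begin{equation}\label{eq:variational}
 \sum_jn_ju_j-\frac a2\int|\nabla u|^2 .
\end{equation}
This settles the case $a=0$.

For $a>0$, by approximation we may use any Lipschitz $u$ which is constant on the discs and vanishes for $|z|\ge\varrho$. Start from
\[
 u=\frac1{2\pi a}\sum_jn_j\log_+\frac{\varrho-\max_i|z_i|}{\max(|z-z_j|,\varrho_j)} .
\]
Green's formula shows that \eqref{eq:variational}, with $u_j=u(z_j)$, has the stated value up to $O(\varepsilon)$. Within distance $2\varrho_j$ of $z_j$, the terms with index $i\ne j$ have gradient $O(\varepsilon/\varrho_j)$. A cut-off which makes them constant on the $j$-th disc therefore changes the energy by $O(\varepsilon)$.
\end{proof}

\subsection{Weak and exact pinning}

Let $D$ be a finite connected graph with couplings $c_e>0$, and let $U,U'$ be disjoint non-empty sets of vertices. For $\mu,\mu'\in(0,\infty]$ define
\[
 Z_{\mu,\mu'}(\xi,\xi')=\sum_{h\in\Z^D}\exp\Big(-\frac12\sum_ec_e(\nabla_eh)^2-\frac\mu2\sum_{x\in U}(h_x-\xi)^2-\frac{\mu'}2\sum_{x\in U'}(h_x-\xi')^2\Big).
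\]
An infinite strength means that $h$ equals the corresponding centre, which must then be an integer. Let $f_{\mu,\mu'}(\xi,\xi')=Z_{\mu,\mu'}(\xi,\xi')/Z_{\mu,\mu'}(0,0)$. This is at most $1$ by Lemma~\ref{lem:RSD}(i), applied with the centres as extra coordinates. For $\mu<\infty$, set
\begin{equation}\label{eq:cap}
 \mathcal C=\min_{\pi}\ \min_{u|_\pi=0}\Big(\sum_ec_e(\nabla_eu)^2+\mu\sum_{x\in U}(1-u_x)^2\Big),
\end{equation}
where $\pi$ runs over paths in $D$ from $U'$ to $U$ and $u$ is real-valued.

\begin{lemma}\label{lem:pin}
For $\mu<\infty$ and $\delta,\xi'>0$,
\[
 f_{\mu,\mu'}(-\delta,\xi')\le f_{\infty,\mu'}(0,\xi')+e^{-\delta^2\mathcal C/2}.
\]
\end{lemma}

\begin{proof}
Add a vertex $g$ of height $\xi'$, joined to each vertex of $U'$ with coupling $\mu'$. If $\mu'=\infty$, identify $U'$ with $g$ instead. Given $h$, declare the edges $e=xy$ open independently with probability $1-e^{-2c_eh_x^+h_y^+}$. Let $A$ be the open cluster of $g$, so that $h>0$ on $A$.

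An edge $xy$ with $x\in A$ and $y\notin A$ is closed, and so it carries the weight
\[
 e^{-\frac12c_e(h_x-h_y)^2-2c_eh_xh_y^+}=e^{-\frac12c_eh_x^2}\,e^{-\frac12c_eh_y^2}\,e^{-c_eh_x|h_y|}.
\]
The last factor is a mixture of the functions $e^{-sh_y^2/2}$, $s\ge0$, because $z\mapsto e^{-b\sqrt z}$ is completely monotone for $b>0$. We sum over the states of the edges not touching $A$. The result is that, for all $\mu$ and $\xi$,
\begin{equation}\label{eq:decomp}
 Z_{\mu,\mu'}(\xi,\xi')=\int\nu(dA,dh_A,dc')\;e^{-\frac\mu2\sum_{U\cap A}(h_x-\xi)^2}\,Y_\mu(\xi).
\end{equation}
Here $\nu$ is a positive measure which does not depend on $\mu$ or $\xi$, the couplings $c'$ on the enlarged graph are at least the original ones, and
\[
 Y_\mu(\xi)=\sum_{h:\,h|_A=0}\exp\Big(-\frac12\sum_ec_e'(\nabla_eh)^2-\frac\mu2\sum_{x\in U\setminus A}(h_x-\xi)^2\Big).
\]
We take $\xi=-\delta$ and split \eqref{eq:decomp} into two parts.

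Suppose $A\cap U=\emptyset$. Lemma~\ref{lem:RSD}(i) gives $Y_\mu(-\delta)\le Y_\mu(0)$. Moreover
\[
 \frac{Y_\mu(0)}{Y_\infty(0)}\le\frac{Z_{\mu,\mu'}(0,0)}{Z_{\infty,\mu'}(0,0)} .
\]
Indeed, each side has the form $\sum_{x\in\Z^U}e^{-\psi(x)}$. On the right, the lattice consists of the heights vanishing on $U\cup\{g\}$. On the left, it is the subgroup of heights vanishing also on $A$, and the quadratic form is larger. So Lemma~\ref{lem:RSD}(iv) applies. By \eqref{eq:decomp}, the integral of $Y_\infty(0)$ over $\{A\cap U=\emptyset\}$ equals $Z_{\infty,\mu'}(0,\xi')$. This part is thus at most $Z_{\mu,\mu'}(0,0)f_{\infty,\mu'}(0,\xi')$.

Suppose $A\cap U\ne\emptyset$. Then $A$ contains a path from $U'$ to $U$. On $U\cap A$ we use $(h_x+\delta)^2\ge h_x^2+\delta^2$, and to $Y_\mu(-\delta)/Y_\mu(0)$ we apply the lower bound of Lemma~\ref{lem:RSD}(i). Together they show that the integrand at $\xi=-\delta$ is at most $e^{-\delta^2\mathcal C/2}$ times the integrand at $\xi=0$. This part is thus at most $e^{-\delta^2\mathcal C/2}Z_{\mu,\mu'}(0,\xi')\le e^{-\delta^2\mathcal C/2}Z_{\mu,\mu'}(0,0)$.
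\end{proof}

\subsection{The annulus}

\begin{proposition}\label{prop:annulus}
Let $a>0$. If $r\to\infty$ and $R/r\to K>1$, then $m_n(r,R)\to n^2\kappa\log K$.
\end{proposition}

\begin{proof}
The lower bound is Proposition~\ref{prop:lower} with $r_1^0=r_1=r$. By \eqref{eq:tri}, it suffices to prove the upper bound for $n=1$.

\emph{Step 1: slitting the annulus.} Let $1/\eta$ be a large integer, and let $\mathsf S=\{(x,y):x>0,\ |y|<\eta\}$. Choose a simply connected Lipschitz polygon $\Omega$, made of squares of the grid $\eta\Z^2$, such that
\[
 \{1-\eta\le|z|\le K+\eta\}\setminus\mathsf S\subset\Omega\subset\{1-9\eta\le|z|\le K+9\eta\}\setminus\mathsf S .
\]
We also require that the part of $\Omega$ in $\{x>0,\ |y|\le3\eta\}$ consists of two rectangles $I\times[\eta,3\eta]$ and $I\times[-3\eta,-\eta]$. Let $M$ be a large integer, and choose a multiple $N$ of $M/\eta$ with $N/r\to1$. Let $D$ be the dual lattice in $N\Omega$. Let $U$ and $U'$ be its parts in $N(I\times[\eta,2\eta])$ and $N(I\times[-2\eta,-\eta])$.

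Take $c_e=1/2\beta$ for the edges inside $U$ or inside $U'$, and $c_e=1/\beta$ for all other edges. The first value has no effect on $f_{\infty,\infty}$. Heights equal to $0$ on $U$ and $1$ on $U'$ correspond to unit flows on the planar dual graph, from the inner boundary arc of $N\Omega$ to the outer one. The graph $G(r,R)$ is obtained from this dual graph by wiring vertices and adding edges. Hence
\begin{equation}\label{eq:slit}
 e^{-m_1(r,R)}\ge f_{\infty,\infty}(0,1).
\end{equation}

\emph{Step 2: softening the pins.} Let $\mu=\lambda^2/N^2$ with $\lambda$ large. We bound $\mathcal C$ from below. Let $\pi$ be a path from $U'$ to $U$, and let $z$ be its first vertex in $U$, which lies on the top row of $U$. For each integer $s\in[N/\lambda,\eta N)$, the vertices of $D$ at sup-distance $s$ from $z$ form a connected arc with at most $8s$ edges. This arc meets $\pi$ and has at least $s$ vertices in $U$. If $u\ge1/2$ somewhere on it, its edges contribute at least $c/s$ to \eqref{eq:cap}. Otherwise its vertices contribute at least $\mu s/4\ge1/4s$. The arcs are disjoint, so $\mathcal C\ge c\log(\eta\lambda)-C$ for large $N$. The same holds with $U$ and $U'$ exchanged.

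Apply Lemma~\ref{lem:pin} once as stated. Then apply it to $1-h$, with $U$ and $U'$ exchanged. This gives
\begin{equation}\label{eq:twice}
 f_{\mu,\mu}(-\delta,1+\delta)\le f_{\infty,\mu}(0,1+\delta)+C(\eta\lambda)^{-c\delta^2}\le f_{\infty,\infty}(0,1)+2C(\eta\lambda)^{-c\delta^2}
\end{equation}
for $0<\delta<1$.

\emph{Step 3: the Gaussian computation.} Divide $U$ and $U'$ into squares $S$ of side $\ell=\eta N/M$. The Poincar\'e inequality gives
\[
 \mu\sum_{x\in S}(h_x-\xi)^2\le\mu\ell^2(\bar h_S-\xi)^2+\frac{\mu\ell^2}4\sum_{e\subset S}(\nabla_eh)^2 .
\]
Choose $M$ so large that $\mu\ell^2=(\lambda\eta/M)^2\le2/\beta$. The last term is then absorbed by raising $c_e$ from $1/2\beta$ to $1/\beta$ inside $U$ and $U'$. Put $\xi_S=-\delta$ for $S\subset U$ and $\xi_S=1+\delta$ for $S\subset U'$. By Lemma~\ref{lem:RSD}(iv),
\[
 f_{\mu,\mu}(-\delta,1+\delta)\ge
 \frac{\E\sum_{m\in\Z}\exp(-\frac12\mu\ell^2\sum_S(\bar h_S+m-\xi_S)^2)}{\E\sum_{m\in\Z}\exp(-\frac12\mu\ell^2\sum_S(\bar h_S+m)^2)},
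\]
where $\E$ is the DG expectation on $D$. By Proposition~\ref{prop:GFF}, the right side converges to the same ratio with $\phi$ in place of $h$ and with $m$ integrated over $\R$.

Let $\varphi$ be the function of $\arg z\in(0,2\pi)$ which equals $-\delta$ up to $3\eta$, equals $1+\delta$ from $2\pi-3\eta$ on, and is linear in between. Then $\bar\varphi_S=\xi_S$ for all $S$. Shift $\phi+m$ by $\varphi$. The Cameron--Martin formula and the symmetry $\phi+m\mapsto-(\phi+m)$ show that the limiting ratio is at least
\[
 \exp\Big(-\frac1{2a}\int_\Omega|\nabla\varphi|^2\Big)\ge\exp\big(-(1+2\delta)^2\kappa\log K-O_K(\eta)\big).
\]
This bound does not depend on $\lambda$. We combine it with \eqref{eq:slit} and \eqref{eq:twice}, let $\lambda\to\infty$, and then let $\delta,\eta\to0$.
\end{proof}

\section*{Part II. Analysis Across Scales}
\addcontentsline{toc}{section}{Part II. Analysis Across Scales}

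\section{Removing a wired set}\label{sec:dec}

We use the following classical inequality \cite{Mon,Dun,KPV}. Consider plane rotators on a finite graph with weight
\[
 \exp\Big(\sum_{xy}J_{xy}\cos(\theta_x-\theta_y)+\sum_xb_x\cos\theta_x+\sum_xb_x'\sin\theta_x\Big),\qquad J,b,b'\ge0 .
\]
Then $\operatorname{Cov}(\cos\theta_x,\sin\theta_y)\le0$ for all $x,y$.

For a list $S$ of vertices, with repetitions allowed, let $W_S(\omega)=\prod_{x\in S}v_\beta(\theta_x-\omega)$.

\begin{lemma}\label{lem:orth}
For the Villain model on any finite graph $H$ and any lists $S,S'$,
\[
 \E_H[W_S(0)W_{S'}(\pi/2)]\le\E_H[W_S(0)]\,\E_H[W_{S'}(\pi/2)].
\]
\end{lemma}

\begin{proof}
Let $Z(b,b')$ be the partition function of the rotator model above. The covariance inequality says that $\partial_s\partial_{s'}\log Z(sb,s'b')\le0$ for $s,s'\ge0$. Hence $Z(b,b')Z(0,0)\le Z(b,0)Z(0,b')$.

The $M$-fold convolution of the probability density proportional to $e^{M\beta\cos\theta}$ converges uniformly to a multiple of $v_\beta$, see \cite{AHPS}. Replace each edge of $H$, and each factor of $W_S(0)$ and $W_{S'}(\pi/2)$, by a chain of $M$ rotator edges with coupling $M\beta$. For a factor of $W_S(0)$, the last edge of the chain is a field $b$. For a factor of $W_{S'}(\pi/2)$, it is a field $b'$. When the field is switched off, the rest of the chain integrates to a constant. Letting $M\to\infty$ proves the lemma.
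\end{proof}

Let $G$ be a finite connected graph whose vertex set is partitioned as $X\sqcup H\sqcup\{g\}$, with no edge between $X$ and $g$. Let $\Sigma$ be the set of vertices of $X$ adjacent to $H$. Let $G^*$ be $G$ with $X$ wired to a vertex $g'$, and set
\[
 \epsilon=2\sum_{k\ge1}F_{G^*}(k\delta_g-k\delta_{g'}).
\]

\begin{lemma}\label{lem:remove}
Let $G-g$ be $G$ with the vertex $g$ deleted. For every charge $\rho$ with sum zero supported in $X$,
\[
 F_{G-g}(\rho)\ge F_G(\rho)-2\epsilon\,F_{G/\Sigma}(\rho).
\]
\end{lemma}

\begin{proof}
We may assume $\epsilon<1$. Let $S$ and $S'$ list the endpoints in $H$ of the edges from $\Sigma$ and from $g$, respectively. Let $\overline W=\frac1{2\pi}\int_0^{2\pi}W_{S'}(\omega)\,d\omega$. This is a non-negative combination of characters of total charge zero.

The law of $\theta_X$ under $\E_G$ has a density with respect to its law under $\E_{G-g}$, namely
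\[
 \mathcal R(\theta_\Sigma)=\frac{\E_{G-g}[\overline W\mid\theta_\Sigma]}{\E_{G-g}[\overline W]} .
\]
We bound the numerator by \eqref{eq:MMP} and the denominator by monotonicity. Writing $\E_H$ for the model on the subgraph induced by $H$, we get
\[
 \mathcal R\le\frac{\E_H[W_S(0)\overline W]}{\E_H[W_S(0)]\,\E_H[\overline W]} .
\]
By rotation invariance, $\E_H[\overline W]=\E_H[W_{S'}(\pi/2)]$. The function $\omega\mapsto\E_H[W_S(0)W_{S'}(\omega)]$ is proportional to the density of $\theta_g-\theta_{g'}$ in $G^*$. Its Fourier expansion at $\omega=\pi/2$ gives
\[
 \E_H[W_S(0)W_{S'}(\pi/2)]\ge(1-\epsilon)\,\E_H[W_S(0)\overline W].
\]
Lemma~\ref{lem:orth} now shows that $\mathcal R\le1/(1-\epsilon)$. Hence $\E_{G-g}|\mathcal R-1|\le2\epsilon$.

The conditional expectation of $e^{i(\rho,\theta)}$ given $\theta_\Sigma$ is the same in $G$ and in $G-g$. By \eqref{eq:MMP} its modulus is at most $F_{G/\Sigma}(\rho)$, and the lemma follows.
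\end{proof}

In our applications, $G^*$ is a translate of some $G(r,R)$. By \eqref{eq:bare}, $\epsilon\to0$ as $R/r\to\infty$, uniformly in $r$.

\section{Propagation across scales}\label{sec:prop}

In this section $a>0$. We fix $n\ne0$ and write $\gamma=n^2\kappa$. The goal is the following statement.

\begin{proposition}\label{prop:RV}
For every $\lambda>0$, $m_n(1,\lambda R)-m_n(1,R)\to\gamma\log\lambda$ as $R\to\infty$.
\end{proposition}

It is useful to allow a source of any radius $r_0\ge1$. For $R\ge r_0$ and $K>1$, put
\[
 d(R)=m_n(r_0,R)-\gamma\log R,\qquad J_K(r)=d(Kr)-d(r/K).
\]
Proposition~\ref{prop:lower} and the monotonicity of $m_n$ in $R$ show that $d$ is almost increasing. That is, for each $\lambda>1$,
\begin{equation}\label{eq:almost}
 d(R')\ge d(R)-o(1)\quad\text{as }R\to\infty,\text{ uniformly in }r_0\le R\le R'\le\lambda R .
\end{equation}

\subsection{Transport by an auxiliary disc}

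\begin{lemma}\label{lem:prop}
For every $\epsilon>0$ there is $K=K(\epsilon)\ge100$ with the following property. For every $L\ge K$ there is $r_1=r_1(\epsilon,L)$ such that, whenever $r\ge r_1$, $r_0\le r/K$ and $J_K(r)\le1$,
\[
 d(Lr)-d(r/K)\le4J_K(r)+\epsilon .
\]
\end{lemma}

\begin{proof}
Write $J=J_K(r)$ and $M=m_n(r_0,r/K)$. We denote by $\err$ any error whose upper limit as $r\to\infty$, uniformly in $r_0$, is bounded by a function of $K$ alone which tends to zero as $K\to\infty$. The constants $C$ do not depend on $K$, $L$ or $r_0$.

Let $y=(\lfloor r\rfloor,0)$. For $R\in\{Kr,Lr\}$, let $G_R$ be $G(r_0,R)$ with the disc $B_{r/K}(y)$ wired to a vertex $b$. Write $\psi_R=\psi_{G_R}$ and $F_R=F_{G_R}$, and consider the charges
\[
 \sigma=n(\delta_o-\delta_\partial),\qquad\tau=n(\delta_b-\delta_\partial).
\]
The Gaussian energy of $p\sigma+p'\tau$ is the quadratic form
\[
 \cE_R(p,p')=\gamma\Big((p^2+p'^2)\log\frac{KR}r+2pp'\log\frac Rr\Big).
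\]
Note that $\cE_R(1,-1)=2\gamma\log K$ does not depend on $R$. Proposition~\ref{prop:lower} gives
\begin{equation}\label{eq:L}
 \psi_R(\sigma+p'\tau)\ge M+\cE_R(1,p')-\err,\qquad p'\in\{1,-2\}.
\end{equation}
Monotonicity and Proposition~\ref{prop:annulus} give
\begin{equation}\label{eq:U}
\begin{aligned}
 \psi_R(\tau)&\le m_n(r/K,R+r)\le\cE_R(0,1)+\err,\\
 \psi_{Kr}(\sigma)&\le m_n(r_0,Kr)=M+\cE_{Kr}(1,0)+J .
\end{aligned}
\end{equation}

\emph{Step 1: moving the charge to $b$.} Apply \eqref{eq:par} to $\sigma$ and $\tau$ in $G_{Kr}$. By \eqref{eq:L}, \eqref{eq:U} and the parallelogram law for $\cE_{Kr}$,
\begin{equation}\label{eq:step1}
 \psi_{Kr}(\sigma-\tau)\le M+2\gamma\log K+2J+\err .
\end{equation}

\emph{Step 2: moving the boundary.} The charge $\sigma-\tau$ vanishes at $\partial$. Apply Lemma~\ref{lem:remove} in $G_{Kr}$ with $g=\partial$ and $X=B_{2r}$. The graph $G^*$ is $G(2r,Kr)$. To bound $F_{G/\Sigma}$, wire everything outside $B_{r/3}\cup B_{r/3}(y)$. By factorisation, \eqref{eq:almost} and Proposition~\ref{prop:annulus},
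\[
 F_{G_{Kr}/\Sigma}(\sigma-\tau)\le e^{-m_n(r_0,r/3)-m_n(r/K,r/3)}\le Ce^{-M-2\gamma\log K}.
\]
Since $J\le1$, this is at most a constant times the lower bound on $F_{Kr}(\sigma-\tau)$ given by \eqref{eq:step1}. The graph $G_{Kr}-\partial$ is a subgraph of $G_{Lr}$. Hence
\begin{equation}\label{eq:step2}
 \psi_{Lr}(\sigma-\tau)\le M+\cE_{Lr}(1,-1)+2J+\err .
\end{equation}

\emph{Step 3: moving the charge to $\partial$.} Apply \eqref{eq:par} to $\sigma-\tau$ and $\tau$ in $G_{Lr}$. By \eqref{eq:L}, \eqref{eq:U} and \eqref{eq:step2},
\begin{equation}\label{eq:step3}
 \psi_{Lr}(\sigma)\le2\psi_{Lr}(\sigma-\tau)+2\psi_{Lr}(\tau)-\psi_{Lr}(\sigma-2\tau)\le M+\gamma\log(KL)+4J+\err .
\end{equation}

\emph{Step 4: removing $b$.} The charge $\sigma$ vanishes at $b$. Apply Lemma~\ref{lem:remove} in $G_{Lr}$ with $g=b$ and with $X$ the complement of $B_{r/3}(y)$. The graph $G^*$ is a translate of $G(r/K,r/3)$. To bound $F_{G/\Sigma}$, wire $B_{2r}\setminus B_{r/3}$, which contains $\Sigma$. This gives
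\[
 F_{G_{Lr}/\Sigma}(\sigma)\le e^{-m_n(r_0,r/3)-m_n(2r,Lr)}\le Ce^{-M-\gamma\log(KL)} .
\]
This is at most a constant times the lower bound on $F_{Lr}(\sigma)$ given by \eqref{eq:step3}. The graph $G_{Lr}-b$ is a subgraph of $G(r_0,Lr)$. Hence $m_n(r_0,Lr)\le M+\gamma\log(KL)+4J+\err$, which is the claim once $K$ is large.
\end{proof}

\subsection{Iteration}

Let $K_*=K(1/4)$ and $r_*=r_1(1/4,K_*^{13})$. These do not depend on $r_0$.

\begin{lemma}\label{lem:seed}
Fix $r_0$. Suppose that $J_{K_*}(r)\le1$ for some $r\ge\max(r_*,K_*r_0)$. Then $d(\lambda R)-d(R)\to0$ as $R\to\infty$, for every $\lambda>0$.
\end{lemma}

\begin{proof}
Let $\epsilon\le1/4$ and $K=K(\epsilon)$. Suppose that $J_K(r)\le1$ for some $r\ge\max(r_1(\epsilon,K^{13}),Kr_0)$. By Lemma~\ref{lem:prop} with $L=K^{13}$,
\[
 \sum_{i=0}^6J_K(K^{2i}r)=d(K^{13}r)-d(r/K)\le4J_K(r)+\epsilon .
\]
So $J_K(K^{2i}r)\le\frac12J_K(r)+\frac\epsilon6\le1$ for some $i\in\{1,\dots,6\}$. Repeating the argument, we find radii $r^{(j)}\to\infty$ with $r^{(j+1)}\le K^{12}r^{(j)}$ and $\limsup_jJ_K(r^{(j)})\le\epsilon/3$.

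Fix $\lambda>1$. For large $R$, the interval $[R,\lambda R]$ is contained in $[r^{(j)}/K,\lambda K^{12}r^{(j)}]$ for some $j$. Lemma~\ref{lem:prop} with $L=\lambda K^{12}$, together with \eqref{eq:almost}, gives
\begin{equation}\label{eq:limsup}
 \limsup_{R\to\infty}\big(d(\lambda R)-d(R)\big)\le3\epsilon\qquad\text{for every }\lambda>1 .
\end{equation}
By hypothesis this applies with $\epsilon=1/4$. But then $J_K(r)\le1$ for every $K$ and all large $r$, so \eqref{eq:limsup} holds for every $\epsilon$. The matching lower bound is \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:RV}]
We first treat a large source. By Proposition~\ref{prop:annulus},
\[
 J_{K_*}(K_*r_0)\le m_n(r_0,K_*^2r_0)-2\gamma\log K_*\to0\qquad\text{as }r_0\to\infty .
\]
So Lemma~\ref{lem:seed} applies for some $r_0$, which we now fix. In particular $m_n(r_0,R)=(\gamma+o(1))\log R$.

We transfer this bound to a point source. Let $k$ be the vector of values of a flow on the edges leaving $B_{r_0}$, and let $\rho_k$ be the charge which it deposits at their outer endpoints. We decompose \eqref{eq:flows} according to $k$, keep only $k=0$ in the denominator, and use monotonicity. This gives
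\[
 e^{-m_n(r_0,R)}\le\sum_{k:\,\sum_ek_e=n}e^{-|k|^2/2\beta}\,F_{G(1,R)}(\rho_k-n\delta_\partial).
\]
Each correlation on the right is at most $e^{-m_n(r_0+1,R)}$, which is at most $R^{-\gamma+o(1)}$ by \eqref{eq:almost}. So for fixed $\epsilon>0$, the terms with $|k|^2>\epsilon\log R$ are negligible compared with the left side. Hence there is $k$ with $|k|^2\le\epsilon\log R$ and
\[
 \psi_{G(1,R)}(\rho_k-n\delta_\partial)\le(\gamma+o(1))\log R .
\]
Routing $k$ from the origin along fixed paths, Lemma~\ref{lem:RSD}(i) gives $\psi_{G(1,R)}(n\delta_0-\rho_k)\le C|k|^2$, with $C$ depending on $r_0$. By \eqref{eq:tri}, for every integer $j\ge1$,
\[
 m_n(1,R)\le\big((1+j^{-1})\gamma+C(1+j)\epsilon+o(1)\big)\log R .
\]
Letting $\epsilon\to0$ and then $j\to\infty$ gives $m_n(1,R)\le(\gamma+o(1))\log R$.

Now take $r_0=1$. We have shown that $d(R)\le o(\log R)$, so there are arbitrarily large $r$ with $J_{K_*}(r)\le1$. Lemma~\ref{lem:seed} completes the proof.
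\end{proof}

\section{Multi-point functions}\label{sec:multi}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The existence of $a=\betaeff\in[0,\beta]$ is in Lemma~\ref{lem:thermo}.

Suppose $a=0$. Proposition~\ref{prop:lower} gives $m_1(1,2R)-m_1(1,R)\to\infty$, so $m_1(1,R)/\log R\to\infty$. By monotonicity and factorisation, the two-point function is at most $e^{-2m_1(1,|x-y|/3)}$. This proves (i).

Suppose $a>0$, and define
\[
 A_n(N)=N^{n^2\kappa}e^{-m_n(1,N)} .
\]
These functions are slowly varying by Proposition~\ref{prop:RV}. Fix the points $z_j$ and a large $K$, and let $G=G(1,KN)$. For $\mathbf n\in\Z^q$, not necessarily of sum zero, let $\rho_{\mathbf n}=\sum_jn_j(\delta_{x_j}-\delta_\partial)$ and
\[
 \mathcal D(\mathbf n)=\psi_G(\rho_{\mathbf n})-\sum_jm_{n_j}(1,N)-\kappa\Big(\sum_jn_j^2\log K+2\sum_{i<j}n_in_j\log\frac K{|z_i-z_j|}\Big).
\]
Below, constants may depend on the $z_j$ but not on $K$.

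Apply Proposition~\ref{prop:lower} with $r_j^0=1$ and $r_j=N/K$, and use Proposition~\ref{prop:RV}. This gives $\liminf_N\mathcal D(\mathbf n)\ge-C/K$ for every $\mathbf n$.

If $\mathbf n$ has a single non-zero entry $n_j$, then $\psi_G(\rho_{\mathbf n})\le m_{n_j}(1,KN+|x_j|)$ by monotonicity. So $\limsup_N\mathcal D(\mathbf n)\le C/K$ in this case, by Proposition~\ref{prop:RV}. If $\mathbf n$ and $\mathbf n'$ have disjoint supports, then the terms subtracted in $\mathcal D$ satisfy the parallelogram law exactly, because $m_{-n}=m_n$. Thus \eqref{eq:par} gives
\[
 \mathcal D(\mathbf n+\mathbf n')\le2\mathcal D(\mathbf n)+2\mathcal D(\mathbf n')-\mathcal D(\mathbf n-\mathbf n').
\]
By induction on the size of the support, $\limsup_N|\mathcal D(\mathbf n)|\le C/K$ for every $\mathbf n$.

Now let $\sum_jn_j=0$ and $\rho=\rho_{\mathbf n}$. The terms in $\log K$ cancel, and we obtain
\begin{equation}\label{eq:wired}
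 F_G(\rho)=e^{O(1/K)+o(1)}\prod_je^{-m_{n_j}(1,N)}\prod_{i<j}|z_i-z_j|^{2\kappa n_in_j}.
\end{equation}
By monotonicity,
\[
 F_{G-\partial}(\rho)\le\E_{\beta,\Z^2}\big[e^{i(\rho,\theta)}\big]\le F_G(\rho).
\]
Apply Lemma~\ref{lem:remove} with $g=\partial$ and $X=B_{TN}$, where $T=\max_j|z_j|+2$. Let $\eta=\min(1,\min_{i\ne j}|z_i-z_j|/3)$. Wiring everything outside the discs $B_{\eta N}(x_j)$ gives
\[
 F_{G/\Sigma}(\rho)\le\prod_je^{-m_{n_j}(1,\eta N)}\le CF_G(\rho),
\]
by Proposition~\ref{prop:RV} and \eqref{eq:wired}. The parameter $\epsilon$ of the lemma tends to zero as $K\to\infty$, uniformly in $N$. So, letting $N\to\infty$ and then $K\to\infty$,
\[
 \E_{\beta,\Z^2}\big[e^{i(\rho,\theta)}\big]=(1+o(1))\prod_je^{-m_{n_j}(1,N)}\prod_{i<j}|z_i-z_j|^{2\kappa n_in_j}.
\]
Since $2\sum_{i<j}n_in_j=-\sum_jn_j^2$ and $2\kappa=1/2\pi\betaeff$, this is \eqref{eq:main}. Formula \eqref{eq:two} follows by taking $N=|x-y|$ and using translation invariance and the compactness of the set of directions.
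\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:low}]
Let $\beta\ge\beta_0(n)$. By \eqref{eq:PW} the correlation of charge $n$ decays polynomially. If $\betaeff$ were zero, Proposition~\ref{prop:lower} would make it decay faster than any power, as in the proof of (i). So $\betaeff>0$. Comparing \eqref{eq:PW} with \eqref{eq:two}, we see that $A_n(N)^2$ is asymptotic to $C(\beta,n)$ times a power of $N$. As $A_n$ is slowly varying, the power is zero. Thus $\betaeff(n)=\betaeff$ and $A_n(N)\to C(\beta,n)^{1/2}$. We insert this in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crit}]
The paper \cite{OAI1} considers $2\pi\Z$-valued heights $\sigma$. For the nearest-neighbour interaction their weight is $\exp(-\|\nabla\sigma\|^2/2k)$. Its structural coefficient $a(k)$ is the limit of $|D|^{-1}\Var(\nabla\sigma,\mathbf e_1)$ along free squares $D$, so that $a(4\pi^2\beta)=4\pi^2\betaeff$. By \cite[Theorem~1.1 and the paragraph following it]{OAI1}, the set $\{k:a(k)>0\}$ is a closed half-line, and $a(k)=8\pi$ at its endpoint. By Theorem~\ref{thm:main}, this endpoint is $4\pi^2\beta_c$. Hence $\betaeff=2/\pi$ at $\beta_c$, the value predicted in \cite{NK}, and $1/2\pi\betaeff=1/4$.
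\end{proof}

\end{document}
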